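\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\title{Critical energy of a single well\\ in multi-well potentials.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\footnotesize We use analytic continuation in the coefficients of a two-dimensional potential to find the lowest energy at which a given well contains chaotic motion. Geometrical criteria place this energy at the onset of negative curvature and declare some wells free of chaos. We prove that for almost every polynomial potential of any fixed degree $d\ge3$ it is the bottom of the well, in every well. Horseshoes exist on an open dense set of low energies, where the potential is strictly convex. Two free coefficients are enough: for any analytic well the conclusion holds after adding $(a+bx)y^2$, unless $(a,b)$ lies on one of countably many curves. For the families of the lowest umbilic catastrophes it extends to the whole range of energies in which the axial orbit is elliptic. The proof shows that exponentially small splittings of separatrices are nonzero without computing them. Chaos is understood throughout in the topological sense.}

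\section{Mixed state. Definition of the critical energy.}

A particle with Hamiltonian $H=(p_x^2+p_y^2)/2+U(x,y)$ may appear chaotic in one well of $U$ and regular in another at the same energy. Berezovoj, Bolotin and Ivashkevych \cite{BBI} examined this mixed state for two umbilic potentials of the family
\begin{equation}\label{umb}
U=P(x)+(a+bx)y^2 .
\end{equation}
Their $D_5$ potential has $P=\frac14x^4-x^2$ and $(a,b)=(2,1)$. Their $D_7$ potential has $P=\frac38x^2-\frac12x^4+\frac16x^6$ and $(a,b)=(\sqrt2,1)$. A cubic $P$ gives the generalized H\'enon--Heiles system.

From computed Poincar\'e sections they drew the following rule. A well whose low-energy section shows no hyperbolic point has no chaos. In the other wells chaos begins when $\mu(E)$ becomes positive, where $\mu(E)$ is the fraction of the energy surface on which a sectional curvature of the Eisenhart metric is negative. This curvature is a positive multiple of the Hessian of $U$ evaluated on the normal to the velocity. Hence $\mu(E)=0$ on an interval of energies above any nondegenerate minimum.

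To test such a rule rigorously we need a definition. Fix a nondegenerate minimum, with value $E_{\min}$. We call an energy $E$ \emph{chaotic} for this well if some hyperbolic periodic orbit of energy $E$ has a transverse homoclinic orbit and passes through the component of $\{U<E\}$ containing the minimum. The well then contains a horseshoe, with exponentially unstable orbits and positive topological entropy. This property is open in $E$ and in the coefficients of $U$. The \emph{critical energy} $E_{cr}$ of the well is the infimum of its chaotic energies.

\section{Criteria for the onset of chaos.}

The negative curvature criterion \cite{Toda} and its Riemannian refinements \cite{CPC,Hor} estimate the onset of chaos from local properties of $U$. They are supported by numerical evidence and are not theorems.

Rigorous results are available near the rim of a well. A saddle with a homoclinic loop and nontrivial scattering produces horseshoes at energies close to its own \cite{Ler,MHO,GR}. See \cite{dPS} for energies slightly above a saddle on a convex critical level.

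The earlier results closest to ours are those of Zehnder \cite{Zeh} and Genecand \cite{Gen}: an elliptic point of a generic analytic area-preserving map is a limit of transverse homoclinic points. Recent work treats hyperbolic orbits of generic potentials at low energy \cite{EGP} and chaos in generic analytic billiards \cite{BFLS}. All these results perturb in an infinite-dimensional space of functions. They give no information on a family such as \eqref{umb}, or on polynomials of a fixed degree.

In a given family the obstacle is that the separatrices near the bottom of a well split by an exponentially small amount. Asymptotic formulas for such splittings contain a Stokes constant, whose nonvanishing is usually checked numerically \cite{GL}. Near a nonresonant minimum one has to deal with infinitely many resonances, of unbounded order.

The question posed in \cite{BBI} is whether the critical energy of each well can be found from the potential without integrating the equations of motion. For typical potentials we obtain the following answer.

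\begin{theorem}
Let
\begin{equation}\label{V}
U=\tfrac12x^2+\tfrac12(a+bx)y^2+R(x,y),
\end{equation}
where $R$ is a fixed real-analytic function with $R=O(|x|^3+|y|^3)$. There is a countable union $\Sigma$ of analytic arcs and points in the half-plane $a>0$ such that, for $(a,b)\notin\Sigma$, the well at the origin has the following properties.

(i) The chaotic energies are open and dense in some interval $(0,E_0)$. In particular $E_{cr}=E_{\min}$.

(ii) Suppose that $R$ is even in $y$. Let $(0,E_s)$ be the range of energies of the oscillations along the $x$-axis about the origin, up to the first critical point of $U(x,0)$ that they meet. Then the chaotic energies are open and dense in the set of $E\in(0,E_s)$ at which this axial orbit is elliptic.
\end{theorem}

\begin{corollary}
Fix a polynomial $P$. For all $(a,b)$ outside countably many analytic arcs and points, (i) and (ii) hold at every nondegenerate minimum of \eqref{umb} on the $x$-axis, with energies measured from that minimum.
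\end{corollary}

\begin{corollary}
Let $d\ge3$. For Lebesgue almost every polynomial $U(x,y)$ of degree at most $d$, property (i) holds at every local minimum.
\end{corollary}

Exceptional curves cannot be avoided: if $R$ depends only on $x$, the system separates on the line $b=0$.

The proof continues the splitting at each resonance through complex parameters to a limit in which the return map is a cubic H\'enon map. There Ushiki's theorem \cite{Ush} forbids the separatrices to coincide. Analytic continuation of a splitting in a real parameter is a known device (see, e.g., \cite{Xia}). Here complex parameters are used to go around the values at which the resonance degenerates. The limit is a version of the tight-binding approximation \cite{AKKS}, which we derive in the form needed.

\section{Separatrices of a weak resonance.}

Call $\rho=p/q>0$ \emph{admissible} if the fraction is reduced and $q\ge6$ is even. Admissible numbers are dense in $(0,\infty)$. Fix one, and put $\zeta=e^{2\pi i\rho}$.

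A \emph{resonant family} is a family $f=f_\delta$ of germs of $(\mathbb C^2,0)$, holomorphic in $(z,w,\delta)$ near $0$, that preserve $dz\wedge dw$ and have linear part
$$\mathrm{diag}(e^{i\alpha},e^{-i\alpha}),\qquad \alpha=2\pi\rho+\delta .$$
It is \emph{real} if it preserves the plane $w=\bar z$ for real $\delta$.

Finitely many steps of Birkhoff normalization \cite{MH} bring $f$ to the form
\begin{equation}\label{nf}
z\mapsto ze^{iA(I)}+k_1w^{q-1}+O_q,\qquad
w\mapsto we^{-iA(I)}+k_2z^{q-1}+O_q .
\end{equation}
Here $I=zw$, $A(I)=\alpha+\tau I+\dots$ is a polynomial, and $O_q$ denotes terms of degree at least $q$. At each step we use a homogeneous generating Hamiltonian without resonant terms. The normalization then depends holomorphically on $f$, preserves reality, and commutes with \emph{diagonal rescalings} $(z,w)\mapsto(\kappa_1(\delta)z,\kappa_2(\delta)w)$.

We call the family \emph{nondegenerate} if $\tau k_1k_2\ne0$ at $\delta=0$, and assume this for the rest of the section.

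The map $F=f^q$ also has the form \eqref{nf}, with $A$ replaced by $\Omega=q(A-2\pi\rho)$ and $k_j$ replaced by coefficients $c_j$. At $\delta=0$ these are $c_1=q\zeta^{-1}k_1$ and $c_2=q\zeta k_2$. Let $I_0=-\delta/\tau+O(\delta^2)$ be the small root of $\Omega$, and write $\Omega'=\Omega'(I_0)$.

For small \emph{real} $\lambda>0$ determine complex numbers $\delta$ and $z_0$ from
\begin{equation}\label{branch}
\lambda^4=4q^2\Omega'^2c_1c_2I_0^q,\qquad z_0^q=\frac{\lambda^2}{2iq\Omega'c_2}.
\end{equation}
There are $q^2$ small solutions, each analytic in $\lambda$. We call them \emph{branches}. On a branch we introduce coordinates $(\varphi,J)$, with $\varphi$ defined modulo $2\pi q$, by
$$
I=I_0+\frac{\lambda J}{q\Omega'},\qquad z=z_0\,(I/I_0)^{1/2}e^{i\varphi/q},\qquad w=I/z .
$$
They are unchanged by diagonal rescalings.

For bounded complex $(\varphi,J)$, both $z$ and $w$ are of order $|\delta|^{1/2}$, while $\lambda$ is of order $|\delta|^{q/4}$. Under $F$, the angle $\varphi$ increases by $q\Omega(I)+O(|\delta|^{q/2-1})$, and $I$ increases by $c_2z^q+c_1w^q+O(|\delta|^{(q+1)/2})$. By \eqref{branch},
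$$c_2z_0^q=-c_1(I_0/z_0)^q=\frac{\lambda^2}{2iq\Omega'} .$$
Since $q\ge6$, it follows that
\begin{equation}\label{pend}
F=\mathrm{id}+\lambda X,\qquad X=X_0+O(|\delta|^{1/2}),\qquad X_0(\varphi,J)=(J,\sin\varphi),
\end{equation}
uniformly on bounded complex sets. Thus on every branch $F$ approximates a step of the same pendulum flow. The next lemma is a holomorphic version of a standard fact about such maps \cite{FS}.

\begin{lemma}\label{graphs}
There is $\lambda_0>0$ such that for $0<\lambda<\lambda_0$, on each branch, $F$ has saddle fixed points $\xi_0$ and $\xi_1$ near $(0,0)$ and $(2\pi,0)$. Their manifolds $W^u(\xi_0)$ and $W^s(\xi_1)$ contain graphs $J=J^+(\varphi)$ and $J=J^-(\varphi)$, close to $J=2\sin(\varphi/2)$, over a fixed complex disc about $\pi$.

The splitting function $\Delta=J^+-J^-$ is analytic in $\lambda$ and holomorphic in any further parameters of the family. For uniform convergence on a fixed polydisc in $(z,w,\delta)$, the number $\lambda_0$ can be chosen locally constant, and $\Delta$ depends continuously on the family.
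\end{lemma}

\begin{proof}
The fixed points are the zeros of $X$ given by the implicit function theorem. The multipliers of $\xi_0$ are $\nu^{\pm1}$, with $\nu=1+\lambda+o(\lambda)$. We seek $W^u(\xi_0)$ in the form
$$\Xi(s)=\xi_0+\sum_{k\ge1}\Xi_ks^k,\qquad F(\Xi(s))=\Xi(\nu s),$$
where $\Xi_1$ is the eigenvector with first component $4$. For $k\ge2$ the equation reads
$$\Xi_k=\lambda\bigl(\nu^k-DF(\xi_0)\bigr)^{-1}N_k .$$
Here $N_k$ is the $k$-th Taylor coefficient of the nonlinear part of $X$ at $\xi_0$, evaluated on $\Xi$.

Since $|\nu^k-\nu^{\pm1}|\ge|\nu|^2-|\nu|\ge\lambda/2$, the matrices multiplying $N_k$ are bounded uniformly in $k$ and $\lambda$. The system is therefore a contraction in the norm $\sum|\Xi_k|r^k$, for a small $r$ independent of $\lambda$. As $\lambda\to0$ these matrices tend to $(k-DX_0(0,0))^{-1}$. Hence $\Xi$ tends to the pendulum separatrix
$$\Xi^0(s)=\bigl(4\arctan s,\ 4s/(1+s^2)\bigr).$$

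Extend $\Xi$ by $\Xi(s)=F^n(\Xi(\nu^{-n}s))$, with $n=\lfloor T/\lambda\rfloor$ and $T$ large and fixed. By \eqref{pend} the iterates are Euler polygons for $X_0$ with a vanishing error. So $\Xi\to\Xi^0$ on a complex neighbourhood of $[0,1]$. Near $s=1$ the limit is a graph over $\varphi$ near $\pi$, and this gives $J^+$. The same argument for $F^{-1}$ at $\xi_1$ gives $J^-$.

Every step depends holomorphically on the data. The estimates use only a bound for $f$ on a fixed polydisc and a lower bound for $|\tau k_1k_2|$.
\end{proof}

We call a branch \emph{closed} if $\Delta\equiv0$ for all $\lambda$ in some interval. By analyticity this then holds for all $\lambda\in(0,\lambda_0)$.

\begin{lemma}\label{cont}
Let nondegenerate resonant families depend holomorphically on a point $m$ of a connected complex manifold. If one branch is closed for all $m$ in some open set, then every family has a closed branch.
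\end{lemma}

\begin{proof}
Join the open set to a given point by a path, and choose $\lambda_0$ common to a neighbourhood of the path. The solutions of \eqref{branch} continue holomorphically along it. For each $\lambda<\lambda_0$, the identity theorem carries the equality $\Delta\equiv0$ to the end of the path.
\end{proof}

Now let the family be real. Take real $\delta$ of the sign for which $I_0>0$. Since $c_2=\bar c_1$ and $\Omega$ is real, \eqref{branch} has a solution with $\lambda>0$, and $|z_0|^2=I_0$. We call such a branch \emph{real}. On it, real $(\varphi,J)$ represent points of the plane $w=\bar z$.

\begin{lemma}\label{horse}
If $\Delta\not\equiv0$ at a small value of $\lambda$ on a real branch, then the real map $f$ has a hyperbolic periodic orbit with a transverse homoclinic orbit.
\end{lemma}

\begin{proof}
By \eqref{nf}, $f$ shifts $\varphi$ by $2\pi p+o(1)$ and changes $J$ by $o(1)$. Choose $k$ with $kp\equiv1\pmod q$. Then $G=f^k$ commutes with $F$, sends $\xi_0$ to $\xi_1$, and satisfies $G^q\xi_0=\xi_0$.

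We first show that $\Delta$ changes sign. Let $S$ be a vertical segment joining the two graphs at a point near $\pi$ where $\Delta\ne0$. Let $C$ be the path that follows $W^u(\xi_0)$ from $\xi_0$ to $S$, then $S$, and then $W^s(\xi_1)$ to $\xi_1$. The curve $C+GC+\dots+G^{q-1}C$ is closed, so it has the same signed area as its image under $F$. The difference of the two curves is the sum of the $q$ loops $G^j(FC-C)$, which have equal signed areas. Hence the loop $FC-C$ has signed area zero.

This loop bounds the region between the two graphs cut off by $S$ and $FS$. The arc $FS$ lies to the right of $S$ by \eqref{pend}, and meets the graphs only at its ends. If $\Delta$ did not change sign, the signed area would be nonzero.

Thus $W^u(\xi_0)$ crosses $W^s(G\xi_0)$ topologically. The iterates of a crossing arc follow any compact piece of $W^u(G\xi_0)$ arbitrarily closely, so they cross $W^s(G^2\xi_0)$. Continuing in this way, we find that $W^u(\xi_0)$ crosses $W^s(\xi_0)$.

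A topological crossing of the stable and unstable manifolds of a saddle gives a compact invariant set of positive entropy \cite{BW}. For a smooth surface diffeomorphism, every neighbourhood of such a set contains a transverse homoclinic orbit \cite{Kat}.
\end{proof}

\section{The cubic H\'enon map.}

Consider the polynomial automorphism of $\mathbb C^2$ defined by
\begin{equation}\label{henon}
u_{n+1}+u_{n-1}=2\cos\alpha\;u_n+u_n^3,\qquad\alpha=2\pi\rho+\delta .
\end{equation}
In eigencoordinates with $u=z+w$ it is a resonant family.

\begin{lemma}\label{hen}
For every admissible $\rho$, the family \eqref{henon} is nondegenerate and has no closed branch.
\end{lemma}

\begin{proof}
In normal coordinates $u=z+w+O_3$. Comparing the coefficients of $z^2w$ in \eqref{henon} gives $-2\tau\sin\alpha=3$. Hence $\tau\ne0$.

Suppose that $k_2=0$ at $\delta=0$. Restrict $u$ to the normal coordinate axis $w=0$. This gives a series $u(z)=z+\sum_{k\ge2}\beta_kz^k$ with
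$$
u(\zeta z)+u(\zeta^{-1}z)-(\zeta+\zeta^{-1})u(z)=u(z)^3+O(z^q).
$$
With $\beta_1=1$, this means that
$$
d_k\beta_k=\sum_{i+j+l=k}\beta_i\beta_j\beta_l\quad(k\le q-1),\qquad
d_k=\zeta^k+\zeta^{-k}-\zeta-\zeta^{-1}.
$$
For $1<k<q-1$ we have $d_k\ne0$. So these $\beta_k$ are rational expressions in $\zeta$ over $\mathbb Q$, and they vanish for even $k$. Since $d_{q-1}=0$, the sum on the right must vanish at $k=q-1$.

Apply the automorphism of the cyclotomic field that sends $\zeta$ to $e^{2\pi i/q}$. It makes every $d_k$ with $1<k<q-1$ negative. By induction, $\beta_k$ then has sign $(-1)^{(k-1)/2}$ for odd $k<q-1$. All terms with odd indices in the sum for $k=q-1$ therefore have the same sign, and the sum is nonzero. This contradiction shows that $k_2\ne0$. Replacing $\zeta$ by $\zeta^{-1}$ gives $k_1\ne0$.

The absence of closed branches is a case of Ushiki's theorem \cite{Ush}. We include a proof, since our parameters and saddles are complex. As $F$ is an automorphism of $\mathbb C^2$, the linearizing parametrizations of $W^u(\xi_0)$ and $W^s(\xi_1)$ extend by iteration to entire injective immersions $\Xi^+,\Xi^-:\mathbb C\to\mathbb C^2$.

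Let $\mathcal O$ be the set of $s$ at which the germ of the curve $\Xi^+$ coincides with the germ of $\Xi^-$ at some point $h(s)$. The set $\mathcal O$ is open, and $h$ is holomorphic and injective on it. Suppose that $\Delta\equiv0$, so that $\mathcal O$ is nonempty.

Let $s_n\in\mathcal O$ tend to a point $s_*\notin\mathcal O$. Then $h(s_n)\to\infty$. Otherwise two curve germs would meet in an accumulating sequence of points and would coincide, giving $s_*\in\mathcal O$.

Extend $1/h$ by zero outside $\mathcal O$. Apart from at most one pole, it is continuous on $\mathbb C$ and holomorphic off its zero set. By Rad\'o's theorem it is holomorphic there. Thus $h$ is meromorphic on $\mathbb C$ and injective off its poles, so it is a M\"obius map.

Finally, $0\notin\mathcal O$, because $\xi_0\notin W^s(\xi_1)$. Hence $h(0)=\infty$ and $h(\infty)$ is finite. The entire map $\Xi^+=\Xi^-\circ h$ is then bounded, which contradicts Liouville's theorem.
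\end{proof}

\section{Investigation of a single well by analytic continuation.}

Put $E=\varepsilon^2/2$ and rescale coordinates and momenta by $\varepsilon$. The motion in the potential \eqref{V} takes place on the level
\begin{equation}\label{scaled}
\tfrac12(p_x^2+x^2)+\tfrac12p_y^2+\tfrac12(a+Bx)y^2+\varepsilon^{-2}R(\varepsilon x,\varepsilon y)=\tfrac12,\qquad B=\varepsilon b .
\end{equation}
We treat $(a,B,\varepsilon)$ as independent parameters. The left side is analytic also at $\varepsilon=0$. There the system has the periodic orbit $x=\cos\theta$, $y=0$, whose normal variational equation is Mathieu's equation
\begin{equation}\label{mat}
y_{\theta\theta}+(a+B\cos\theta)y=0 .
\end{equation}
We use the section $p_x=0$ at the left turning point, with coordinates $(y,p_y)$. Let $M$ be the derivative of the return map at its fixed point. In the elliptic case write $\mathrm{tr}\,M=2\cos2\pi\varrho$, where $\varrho$ is the rotation number.

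We need the following standard facts about a Hill equation with spectral parameter $a$ \cite{MW}. For each $\rho>0$ with $2\rho\notin\mathbb Z$ there is exactly one $a$ with $\varrho=\rho$. It is a simple eigenvalue of the boundary problem with multiplier $e^{2\pi i\rho}$, and its number in increasing order depends only on $\rho$. At this value $\partial_a\mathrm{tr}\,M\ne0$ and $M_{12}\ne0$.

Fix an admissible $\rho$. The implicit function theorem continues the periodic orbit and solves
$$\mathrm{tr}\,M=2\cos(2\pi\rho+\delta)\qquad\text{for}\qquad a=a_\rho(B,\varepsilon,\delta).$$
Here $\delta$ is small and $m=(B,\varepsilon)$ lies in a connected complex neighbourhood $\mathcal M$ of the line $\mathbb R\times\{0\}$. In the eigenbasis $(M_{12},e^{\pm i\alpha}-M_{11})$, centred at the fixed point, the return maps are resonant families. They depend holomorphically on $m$ and are real for real $m$.

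We enlarge $\mathcal M$ according to the part of the Theorem under consideration.
\begin{itemize}
\item For (i), let $\mathcal I$ be a compact interval of positive numbers disjoint from $\frac12\mathbb Z$. At $B=\varepsilon=0$ we have $\varrho=\sqrt a$. Hence we may include in $\mathcal M$ a bidisc $|B|,|\varepsilon|<r$, with the same $r$ for all $\rho\in\mathcal I$. Countably many intervals $\mathcal I$ suffice.
\item For (ii), the orbit lies on the axis for all real $B$ and $0\le\varepsilon<\sqrt{2E_s}$. Its normal variational equation is a Hill equation with spectral parameter $a$. Hence we may include a complex neighbourhood of this whole strip.
\end{itemize}

The continuation ends at large $B$. There the coefficient $a$ need not be positive, which plays no role in the argument.

\begin{lemma}\label{limit}
Along a sequence $m=(B,0)$ with $B\to+\infty$, the resonant families converge, after diagonal rescalings, to the family \eqref{henon}. The convergence is uniform on a fixed polydisc in $(z,w,\delta)$.
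\end{lemma}

\begin{proof}
\emph{Reduction.} Put $x=\sqrt{1-2K}\cos\theta$ and $p_x=-\sqrt{1-2K}\sin\theta$. With $\theta$ as time, $(y,p_y)$ evolves under the Hamiltonian $K$, determined by \eqref{scaled} with $\varepsilon=0$. The return map is its flow from $\theta=-\pi$ to $\theta=\pi$. Set
$$
K_2=\tfrac12\bigl(p_y^2+(a+B\cos\theta)y^2\bigr),\qquad g=\tfrac12By^2\cos\theta .
$$
Equation \eqref{scaled} reads $K=K_2+g(\sqrt{1-2K}-1)$. Hence, for small complex $g$ and $K_2$,
\begin{equation}\label{K}
K=K_2-gK_2\bigl(1+O(|g|+|K_2|)\bigr).
\end{equation}

\emph{The Floquet solution.} Let $a_*=a_\rho(B,0,0)$. Let $\psi$ solve \eqref{mat} for $a=a_*$, with $\psi(\theta+2\pi)=\zeta\psi(\theta)$. Put $\ell=(B/2)^{1/4}$ and $s=\ell\theta$, and let primes denote $d/ds$. On $|s|\le\pi\ell$,
$$
-\psi''+Q\psi=\Lambda\psi,\qquad Q=2\ell^2\bigl(1-\cos(s/\ell)\bigr),\qquad\Lambda=(a_*+B)/\ell^2 .
$$
Here $4s^2/\pi^2\le Q\le s^2$, and $Q\to s^2$ locally uniformly. Normalize $\psi$ in $L^2(ds)$.

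The number of the eigenvalue is fixed, so the min-max principle with compactly supported test functions shows that $\Lambda$ is bounded. Thus $\int(|\psi'|^2+s^2|\psi|^2)$ is bounded. Along a subsequence, $\Lambda\to\Lambda_\infty$ and $\psi$ converges in $L^2$ to a normalized solution $\chi$ of
$$-\chi''+s^2\chi=\Lambda_\infty\chi .$$
After a change of phase, $\chi$ is a real Hermite function. Moreover,
$$\int(|\psi'|^2+Q|\psi|^2)=\Lambda\ \to\ \Lambda_\infty=\int(\chi'^2+s^2\chi^2).$$
So the weak convergences $\psi'\to\chi'$ and $\sqrt Q\,\psi\to|s|\chi$ are strong in $L^2$. In particular $\psi-\chi\to0$ uniformly. Since $Q\le4\ell^2$, the equation also gives $\|\psi''\|_2=O(\ell)$, and hence $\sup|\psi'|^2=O(\ell)$.

Write $\psi=\psi_1+i\psi_2$ with real $\psi_1,\psi_2$. Then $\psi_1\to\chi$ and $\psi_2\to0$ in all these senses. The Wronskian $\eta=\psi_1\psi_2'-\psi_2\psi_1'$ is constant, and it is nonzero because $\zeta$ is not real. Integrating it over $[0,1]$ shows that $\eta\to0$.

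\emph{Variation of constants.} Introduce $(u,v)$ and a parameter $t$ by
$$
y=\sigma Y,\quad p_y=\sigma\ell Y',\quad a=a_*+t\ell^2\eta,\quad\sigma^2=\eta/\ell^4,
$$
where $Y=u\psi_1+v\psi_2$ and $Y'=u\psi_1'+v\psi_2'$. Then $dy\wedge dp_y=\sigma^2\ell\eta\,du\wedge dv$, and
$$
g=\eta Y^2\cos\theta,\qquad K_2=\tfrac12\sigma^2\ell^2\bigl(Y'^2+(\Lambda-Q+t\eta)Y^2\bigr).
$$
For bounded complex $(u,v,t)$, both $g$ and $K_2$ are $O(\eta)$, uniformly in $s$. With $s$ as time, the Hamiltonian of $(u,v)$ is $(K-K_2|_{t=0})/(\sigma^2\ell^2\eta)$. By \eqref{K} it equals
$$
\tfrac12tY^2-\tfrac12\cos(s/\ell)\,Y^2\bigl(Y'^2+(\Lambda-Q+t\eta)Y^2\bigr)\bigl(1+O(\eta)\bigr).
$$
Its supremum over a bounded set of $(u,v,t)$ is bounded in $L^1(ds)$. In the same norm it converges to
$$
\tfrac12tu^2\chi^2-\tfrac12u^4\chi^2\bigl(\chi'^2+(\Lambda_\infty-s^2)\chi^2\bigr).
$$
This limit does not depend on $v$. Also,
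$$\int(\Lambda_\infty-s^2)\chi^4=-\int\chi^3\chi''=3\int\chi^2\chi'^2 .$$
By the Cauchy estimates and Gronwall's inequality, the flow over one period therefore converges, uniformly on bounded sets, to the shear
$$
(u,v)\mapsto(u,\ v-tu+\gamma u^3),\qquad \gamma=8\int\chi^2\chi'^2\,ds>0 .
$$

\emph{The limit map.} Identifying the sections $\theta=\pm\pi$ multiplies $u-iv$ by $\zeta$. So the return map converges to the shear followed by this rotation. Eliminating $v$ gives
$$
u_{n+1}+u_{n-1}=(2\cos2\pi\rho-t\sin2\pi\rho)\,u_n+\gamma\sin2\pi\rho\;u_n^3 .
$$
Since $\sin2\pi\rho\ne0$, we may use $\delta$ in place of $t$ on a fixed disc and scale the cubic coefficient to $1$. This is \eqref{henon}. The eigenvectors converge together with the maps. The resulting eigencoordinates differ from those chosen on $\mathcal M$ by a diagonal rescaling.
\end{proof}

\begin{lemma}\label{split}
The nondegenerate points form a connected dense open subset of $\mathcal M$. No branch is closed on a nonempty open subset of it.
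\end{lemma}

\begin{proof}
By Lemmas \ref{hen} and \ref{limit}, the holomorphic function $\tau k_1k_2|_{\delta=0}$ does not vanish identically on $\mathcal M$. The complement of its zero set is therefore connected and dense.

Suppose that a branch is closed on an open set. By Lemma \ref{cont}, every nondegenerate family of the sequence in Lemma \ref{limit} has a closed branch. After the rescalings, Lemma \ref{graphs} provides a common $\lambda_0$ for all late members of the sequence. On their closed branches $\Delta\equiv0$ for all $\lambda<\lambda_0$. There are finitely many branches, so along a subsequence these converge to one branch of \eqref{henon}. By continuity that branch is closed, contradicting Lemma \ref{hen}.
\end{proof}

\begin{proof}[Proof of the Theorem]
For $\varepsilon>0$ the parameters $(a,B,\varepsilon)$ and $(a,b,\varepsilon)$ are analytically equivalent. A fixed potential corresponds to a line on which only $\varepsilon$ varies. Each admissible $\rho$ defines a resonance surface $\varrho=\rho$, parametrized by the real points of $\mathcal M$. We put three kinds of pairs $(a,b)$ into $\Sigma$.

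1. \emph{Pairs with $2\sqrt a\in\mathbb Z$, or with $\varrho$ constant along the line.} Second-order perturbation theory for \eqref{mat} gives
$$a=\varrho^2+\frac{B^2}{2(4\varrho^2-1)}+O(B^3).$$
So for $2\sqrt a\notin\mathbb Z$, the coefficient of $\varepsilon^2$ in $\varrho(a,\varepsilon b,\varepsilon)$ is a polynomial of degree exactly two in $b$, analytic in $a$. We exclude its zeros.

2. \emph{Pairs whose line meets a degenerate point of a resonance surface.} By Lemma \ref{split}, the degenerate points are the zeros of a nonzero analytic function on that surface. They project to countably many arcs and points.

3. \emph{Pairs whose line contains a segment on which a real branch does not split.} Near a nondegenerate point of a resonance surface, consider the side on which $I_0>0$. It contains a one-sided neighbourhood $N$ with analytic coordinates $(m,\lambda)$, where $m$ lies in a real disc and $0<\lambda<\lambda_0$. Countably many such sets cover these sides at all nondegenerate points.

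If $\Delta$ vanished identically on $N$, the real branch would be closed for all nearby complex $m$, contrary to Lemma \ref{split}. So some Taylor coefficient $\Phi$ of $\Delta$ at $\varphi=\pi$ is a nonzero analytic function on $N$.

Cover $N$ by countably many boxes $D\times L$, with $D$ a disc in the $(a,b)$-plane and $L$ an interval of $\varepsilon$. In each box choose $\varepsilon_1\in L$ with $\Phi(\cdot,\cdot,\varepsilon_1)\not\equiv0$, and exclude the zeros of this function. For the remaining pairs, $\Phi$ has only isolated zeros along the line in $N$.

The set $\Sigma$ so obtained is a countable union of analytic arcs and points. Let $(a,b)\notin\Sigma$. For (i), choose $\mathcal I$ with $\sqrt a$ in its interior. Take $\varepsilon_0$ so small that $(\varepsilon b,\varepsilon)$ lies in the bidisc and $\varrho\in\mathcal I$ for $0<\varepsilon<\varepsilon_0$. For (ii), take all $\varepsilon<\sqrt{2E_s}$ at which the axial orbit is elliptic.

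In both cases $\mathrm{tr}\,M$ is analytic in $\varepsilon$, and it is not constant by step 1. Hence the values $\varepsilon_*$ at which $\varrho$ is admissible and $\partial_\varepsilon\varrho\ne0$ are dense in the range considered.

At such a value the resonance is nondegenerate by step 2, and $\delta$ changes sign. So on one side of $\varepsilon_*$ the line enters a set $N$. By step 3 there are values of $\varepsilon$ arbitrarily close to $\varepsilon_*$ with $\Delta\not\equiv0$. By Lemma \ref{horse} the corresponding energies are chaotic. Thus the chaotic energies are dense, and they are open by the persistence of transverse intersections.
\end{proof}

\begin{proof}[Proof of the Corollaries]
Let $x_0$ be a nondegenerate minimum of $P$. Shift $x$ by $x_0$, subtract $P(x_0)$ and rescale time. This brings \eqref{umb} to the form \eqref{V}, with $R=R(x)$ and with coefficients
$$2(a+bx_0)/P''(x_0),\qquad 2b/P''(x_0)$$
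in place of $a$ and $b$. The change of coefficients is linear and invertible, and there are finitely many $x_0$. Corollary 1 follows.

A polynomial of degree at most $d$ with a marked nondegenerate minimum is described by the following data: the position and value of the minimum, the direction of a principal axis, the second derivative along that axis, and the coefficients $(a,b,R)$ of \eqref{V}, where $R$ has no $xy^2$ term. These data form a manifold that maps analytically to the space of polynomials and has the same dimension.

The data for which (i) fails form a Borel set, because being chaotic is an open condition. By the Theorem and Fubini's theorem this set has measure zero, and so does its image. Polynomials with a degenerate critical point also form a set of measure zero. Corollary 2 follows.
\end{proof}

\section{Conclusions.}

For almost every polynomial potential, and for almost every member of the umbilic families \eqref{umb} at its minima on the axis, the critical energy of each well can be read off from the potential: it is the value at the minimum. Horseshoes are present on an open dense set of energies at which $\mu(E)=0$, so negative curvature is not necessary for chaos. Nor is any such well free of chaos. In the umbilic families, horseshoes accompany the axial orbit at an open dense set of the energies at which it is elliptic.

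This is consistent with the sections computed in \cite{BBI}, since our horseshoes lie in thin layers around high-order resonances. It shows that the thresholds observed there can only describe the size of the chaotic region, and that typically the wells of a mixed state do not differ in whether chaos exists.

Three questions remain open here. First, the set $\Sigma$ is not explicit, so the Theorem does not decide an individual potential, including the two particular values of $(a,b)$ used in \cite{BBI}. Second, we have not shown that the chaotic energies have full measure. Third, we make no claim that chaotic orbits fill a positive volume. That property has recently been established for the standard map at strong nonlinearity \cite{OAI,Sli}, a regime far from the one considered here.

\end{document}
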